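# FO ⊆ FO^{10a}[≼] for monadically dependent structures of arity *a* with an arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over every monadically dependent class of relational structures of arity at most $a$, each first-order sentence can be rewritten with $10a$ variables once an order on the domain is available. Any well-order will do, however it interacts with the relations. On finite structures, every first-order property is therefore decided over the class by constant-depth circuits of size $O(n^{10a})$. For hereditary classes of finite structures, each of these two conclusions characterizes monadic dependence, with no complexity-theoretic assumption. The proof compares elements inside regions that can be described by boundedly many parameters, however many variables have already been assigned.

## 1 Introduction

Over some classes of structures, a fixed number of reusable variables is enough to express every sentence of monadic first-order logic (FO). Three variables suffice over linear orders [15], over nested words [1] and over $(\mathbb R,<,+1)$ [2]. Fortin [12] proved the same for linear orders with any number of interval-preserving binary relations. In the other direction, Rossman [18] showed that no fixed number suffices over finite ordered graphs. Without an order the collapse fails even for graphs of degree three, and counting quantifiers do not restore it [7]. These results leave two questions. Which condition on the relations is responsible for a collapse? Must the relations be compatible with the order?

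The first question has a counterpart in algorithmic model theory. A sentence with $k$ variables can be evaluated in time $O(n^k)$, and by constant-depth circuits of that size. A collapse is thus a strong form of non-uniform fixed-parameter tractability of model checking (see [8, 11]). Model checking is tractable on nowhere dense classes [14] and on ordered graphs of bounded twin-width [4]. Dreier, Mählmann and Toruńczyk [10] recently extended this to all *monadically dependent* graph classes, those in which FO cannot encode all graphs. No other hereditary graph class is tractable unless $\mathrm{FPT}=\mathrm{AW}[*]$ [9]. The analogous statement for relations of higher arity appears as a conjecture in [17]. For circuits, Pilipczuk, Siebertz and Toruńczyk [16] obtained a fixed polynomial size and depth $O(\log n)$ on classes of bounded expansion.

**Contribution.** Let $\mathcal C$ be a monadically dependent class of structures of arity at most $a$. We show that every FO sentence is equivalent over $\mathcal C$ to a sentence with $10a$ variables that uses an auxiliary well-order (Theorem 7). The same sentence works for all well-orders. In particular, we do not assume that $\mathcal C$ remains monadically dependent when the order is added, which is already false for matchings.

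This gives circuits of constant depth and fixed polynomial size on every monadically dependent class, in every arity. It implies the non-uniform version of the theorem of [10], which we do not use, and of the tractability half of the conjecture in [17]. We also prove an unconditional converse for hereditary classes (Theorem 9).

The proof rests on a theorem of Braunfeld and Laskowski [5] about indiscernible sequences. The idea of evaluating a formula by comparing pairs of elements locally is due to Gajarský, Gorsky and Kreutzer [13]. Our chains are modelled on the distance layers in the flips of [9, 17]. Lemma 3 is a locality argument in the tradition of Gaifman and Feferman–Vaught, and Lemma 11 uses definitions by majority, a standard device of stability theory. The new step is Proposition 10: the region in which two elements are compared can be named by $5a-4$ fresh parameters. All earlier variables can then be reused.

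**Outline.** Section 2 fixes the setting. Section 3 introduces chains and constructs them. Section 4 states the main theorem, derives its consequences and proves it. Section 5 lists what remains open.

## 2 Monadic dependence and first-order logic

**Models.** Let $\Gamma$ be a finite relational signature with arities at most $a$, where $a\ge2$. Structures are nonempty and may be infinite. As in [12], formulas may also use monadic predicates $P,Q,\dots$ from an infinite supply. Let $\preceq$ be a new binary symbol. An *ordered member* of a class $\mathcal C$ of $\Gamma$-structures is a member of $\mathcal C$ with any interpretation of the monadic predicates and any well-order $\preceq$. On a finite domain this is any linear order. A class is *hereditary* if it is closed under isomorphism and induced substructures.

**Monadic first-order logic.** We write $\mathrm{FO}[\Gamma]$ and $\mathrm{FO}[\Gamma,\preceq]$ for the formulas without and with the order, and $\mathrm{FO}^k$ for the $k$-variable fragment. The *depth* of a formula is its quantifier depth. Its *width* is the largest number of free variables of a subformula. Renaming bound variables turns a formula of width at most $k$ into an $\mathrm{FO}^k$ formula. We omit vacuous quantifiers. Formulas may mention elements of a structure as *constants*, which do not count as variables.

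**Monadic dependence.** A class $\mathcal C$ is *monadically dependent* if no expansion of a model of $\mathrm{Th}(\mathcal C)$ by monadic predicates has a formula with the independence property. Equivalently, $\mathcal C$ does not transduce all finite graphs [3, 5]. The property is preserved when monadic predicates are added to $\Gamma$.

**Example 1.** Nowhere dense graph classes and classes of bounded twin-width are monadically dependent. So are trees with the ternary nearest-common-ancestor relation. So are linear orders with finitely many interval-preserving relations: by [12], every formula $\Phi(x,y)$ is there a Boolean combination of relations of bounded VC dimension.

**Indiscernible sequences.** We refer to [19] for background. Unless stated otherwise, sequences consist of finite tuples and have order type $\mathbb Q$. A sequence is *indiscernible over* $B$ if its increasing subsequences of any given finite length all have the same type over $B$. It is an *indiscernible set* if this remains true after any reordering. Two sequences are *mutually indiscernible* if each is indiscernible over the other. Examples are two disjoint open intervals of an indiscernible sequence, and two disjoint infinite subsets of an indiscernible set.

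An element $u$ *breaks* an indiscernible sequence $J$ if $J$ is not indiscernible over $u$.

**Theorem 2** (Braunfeld–Laskowski [5, Theorem 1.1 and corrigendum]). *Let $\mathcal C$ be monadically dependent. The following hold in every model of $\mathrm{Th}(\mathcal C)$.*

- **(T)** *If no element of $B$ breaks the indiscernible sequence $J$, then $J$ is indiscernible over $B$.*
- **(D)** *No element breaks both of two mutually indiscernible sequences.*

These properties are called endless indiscernible triviality and dp-minimality.

**Conventions.** For the proof of Theorem 7 we fix a monadically dependent class $\mathcal C$, and include in $\Gamma$ the monadic predicates of the sentence to be translated. We denote by $\mathbb M$ an $\aleph_1$-saturated model of the theory of the ordered members of $\mathcal C$. Every nonempty definable subset of $\mathbb M$ has a least element.

Formulas, definability, types and indiscernibility refer to $\Gamma$ alone, and definable relations may use constants. We add the word *full* when $\preceq$ is allowed. Properties (T) and (D) are only applied to $\Gamma$.

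By *extraction* we mean the usual application of Ramsey's theorem and compactness. If there are arbitrarily long finite sequences whose increasing pairs satisfy given formulas, then there is such a sequence that is fully indiscernible over the parameters involved.

## 3 Simple formulas and chains

**Simple formulas.** A formula without $\preceq$ is *simple* if it has width at most $a$. A relation of arity at most $a$ is *simple over* $D$ if it is defined by a simple formula with constants in $D$.

The *rank* of a formula counts nested quantifiers outside its simple subformulas. Simple formulas have rank $0$, and the rank of a Boolean combination is the maximum of the ranks. If $\exists y\,\varphi$ is not simple, its rank is that of $\varphi$ plus one.

For each simple formula $\varphi(x)$ with a tuple of constants $\bar c$, consider the function that sends $\bar c$ to the least solution of $\varphi$, or to the least element of the domain if there is no solution. *Terms* are compositions of these functions. A set is *closed* if it is closed under them, and $\mathrm{cl}(A)$ is the smallest closed set containing $A$. Minimizing one coordinate at a time gives:

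- **(C)** If $D$ is closed, the lexicographically least tuple of a nonempty relation that is simple over $D$ has all its entries in $D$.

**Chains.** A *split atom* is an atomic formula $\alpha(\bar x,\bar y)$ with a symbol from $\Gamma$, whose variables are divided into two nonempty tuples. Up to renaming there are finitely many. The *trace* of a tuple $\bar v$ on a set $X$, for $\alpha$, is the set of tuples $\bar u$ from $X$ that satisfy $\alpha(\bar u,\bar v)$.

A *chain* of length $r$ is a sequence of sets $Z_0\subseteq\dots\subseteq Z_r$ together with a finite set $T$ of *witnesses*, subject to the following condition. For every $j<r$ and every split atom, each tuple with no entry in $Z_{j+1}$ has the same trace on $Z_j$ as some tuple from $T$. The set $Z_0$ is the *core*.

A Boolean matrix with finitely many distinct columns has finitely many distinct rows. Hence the complements of the $Z_j$, in reverse order, also form a chain. If the $Z_j$ are simple over a closed set $D$, the witnesses of the reversed chain can be taken in $D$: use (C) repeatedly to pick a tuple with a new trace.

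Inside the core, the constants that lie outside a chain can be eliminated. This holds in every structure.

**Lemma 3.** *Let $\psi(\bar x)$ have depth at most $d$ and set of constants $C$. It may use additional monadic predicates. Let $Z_0,\dots,Z_r$ be a chain with witnesses $T$, where $r=a2^d$. Then $\psi$ agrees, on tuples from $Z_0$, with a formula $\psi'$ that may use the predicates $Z_j$ and has its constants in $T\cup(C\cap Z_r)$. The depth and rank of $\psi'$ are at most those of $\psi$.*

*Proof.* We use induction on $\psi$. We also ensure that $\psi'$ has no new free variable, and that it is simple if $\psi$ is. Boolean connectives are immediate.

An atom without variables is replaced by its truth value. Any other atom has fewer than $a$ constants, so for some $j<a$ none of them lies in $Z_{j+1}\setminus Z_j$. Keep the constants in $Z_j$. Replace the tuple of the others, if any, by a tuple from $T$ with the same trace on $Z_j$. An equality between a variable and a constant outside $Z_j$ becomes false.

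Let $\psi=\exists y\,\varphi(\bar x,y)$, and put $h=r/2$. The chain $Z_h,\dots,Z_r$ gives a formula $\varphi'$ that agrees with $\varphi$ on $Z_h$. For each $e\notin Z_h$, the chain $Z_0,\dots,Z_h$ gives a formula $\varphi_e(\bar x)$ that agrees with $\varphi(\bar x,e)$ on $Z_0$. All the $\varphi_e$ have depth less than $d$ and constants in $T\cup(C\cap Z_h)$, so they fall into finitely many classes of logical equivalence. Keeping one from each class, set
$$\psi'=\exists y\,\big(Z_h(y)\wedge\varphi'\big)\ \vee\ \bigvee_e\varphi_e .$$
This formula has all the required properties. ∎

**Small relations.** For the rest of this section, fix an indiscernible sequence $J$ in $\mathbb M$ and a closed set $D$, possibly $\mathbb M$ itself. Let $\mathrm{Br}$ be the set of elements that break $J$. For a relation $\theta(\bar x,\bar y)$, the *link* of $\bar t$ is $\{\bar u:\theta(\bar u,\bar t)\}$.

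**Lemma 4.** *Let $\theta(\bar x,\bar y)$ be definable, and suppose that each of its tuples has at least $|\bar x|$ entries in $\mathrm{Br}$. Then the tuples $\bar t$ with no entry in $\mathrm{Br}$ have finitely many links.*

*Proof.* Suppose not. Not breaking $J$ is expressed by a set of formulas with constants in $J$. Extraction therefore gives a sequence $(\bar t_i)$ with distinct links and no entry in $\mathrm{Br}$, indiscernible over $J$ and the constants of $\theta$. By (T), $J$ is indiscernible over it, so the two sequences are mutually indiscernible.

Take $\bar u$ in exactly one of the links of $\bar t_0$ and $\bar t_1$. By hypothesis, all entries of $\bar u$ break $J$. The sequence $(\bar t_i)$ is not indiscernible over $\bar u$ and the constants of $\theta$. By (T), some entry of $\bar u$ breaks it. This contradicts (D). ∎

Call a relation *$n$-small* if its tuples from $D$ all lie in one definable relation, each of whose tuples has at least $n$ entries in $\mathrm{Br}$. Finite unions of $n$-small relations are $n$-small.

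Let $\bar x$ and $\bar y$ be nonempty. A *base* of $\theta(\bar x,\bar y)$ is a finite set $T$ of $\bar y$-tuples with two properties:

- the link of each member of $T$ is $|\bar x|$-small;
- the set of *exceptional* tuples, those whose link is not the link of a member of $T$, is $1$-small.

**Lemma 5.** *If $\theta(\bar x,\bar y)$ is simple over $D$ and $|\bar x|$-small, it has a base in $D$.*

*Proof.* Let $\hat\theta$ be a definable relation witnessing smallness. After intersecting it with $\theta$, we may assume that the two agree on $D$. By Lemma 4, the tuples with no entry in $\mathrm{Br}$ have finitely many $\hat\theta$-links $L_1,\dots,L_m$. These are definable and consist of tuples from $\mathrm{Br}$. For each $L_i$ that is the $\hat\theta$-link of a tuple from $D$, put one such tuple in $T$. Its $\theta$-link agrees with $L_i$ on $D$, and so is $|\bar x|$-small.

Suppose that a tuple $\bar t$ from $D$ has $\hat\theta$-link $L_i$. Its $\theta$-link agrees on $D$ with that of a member of $T$, and by (C) the two links are equal. So the exceptional tuples from $D$ lie in the definable relation "the $\hat\theta$-link is none of $L_1,\dots,L_m$". Every tuple of that relation has an entry in $\mathrm{Br}$. ∎

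**From bases to chains.** Let $P\subseteq D$, and let $X$ be a set that is simple over $D$. A relation of arity at most $a$ is *available* if it is defined by a simple formula with constants in $P$ and a predicate for $X$. Available relations are simple over $D$.

**Lemma 6.** *Suppose that every available $|\bar x|$-small relation $\theta(\bar x,\bar y)$ has a base in $P$. Let $E$ be an available $1$-small relation. For every $r$ there is a chain of length $r$, made of available $1$-small sets and with witnesses in $P$, whose core contains an entry of every tuple of $E$.*

*Proof.* We first find an available $1$-small set that meets every tuple of $E$. Let $s$ be the arity of $E$, and put $E_1=E$.

Suppose that $E_n$ is available and $n$-small, with $n<s$. For each set $A$ of $n$ coordinates, regard $E_n$ as a relation $\theta_A(\bar x,\bar y)$, where $\bar x$ lists the coordinates in $A$. Choose a base $T_A$ in $P$. Let $Y_n$ be the set of entries of tuples in the links of members of $T_A$, for all $A$. This set is available. By (C), an element of $Y_n\cap D$ occurs in a tuple from $D$ in one of these links. As the links are $n$-small, $Y_n$ is $1$-small.

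Let $E_{n+1}$ consist of the tuples of $E_n$ with no entry in $Y_n$. For such a tuple and any $A$, the subtuple outside $A$ is exceptional for $T_A$. Intersect the definable relations that witness the smallness of $E_n$ and of these exceptional sets, each on its own coordinates. A tuple in the intersection has $n$ entries in $\mathrm{Br}$. Taking $A$ to be their coordinates, we see that it has one more. So $E_{n+1}$ is $(n+1)$-small.

Finally, let $Y_s$ be the set of entries of tuples of $E_s$. It is $1$-small by (C). The required set is $Y_1\cup\dots\cup Y_s$.

Take this set as $Z_0$, and suppose that $Z_j$ has been built. For each split atom $\alpha$, the relation "$\alpha(\bar x,\bar y)$ and all entries of $\bar x$ are in $Z_j$" is available and $|\bar x|$-small. Choose a base in $P$ and add its entries to the witnesses. The exceptional tuples form an available $1$-small relation. By the first part, some available $1$-small set meets them all. Let $Z_{j+1}$ be the union of $Z_j$ and these sets. A tuple with no entry in $Z_{j+1}$ is not exceptional, which is the chain condition. ∎

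## 4 FO collapses to $10a$ variables

**Theorem 7.** *Let $\mathcal C$ be a monadically dependent class of structures of arity at most $a$. Every $\mathrm{FO}[\Gamma]$ sentence is equivalent, over all ordered members of $\mathcal C$, to an $\mathrm{FO}^{10a}[\Gamma,\preceq]$ sentence.*

We give the consequences first. Circuits have unbounded fan-in. Their input consists of the tables of the relations and monadic predicates of a structure on $\{1,\dots,n\}$.

**Corollary 8.** *Over such a class, a formula with $j$ free variables is equivalent to an $\mathrm{FO}^{10a+j}[\Gamma,\preceq]$ formula. Every sentence is decided on the finite members by circuits of constant depth and size $O(n^{10a})$.*

*Proof.* Given $\Phi(x_1,\dots,x_j)$, translate $\exists\bar x\,(\bigwedge_iP_i(x_i)\wedge\Phi)$, where the $P_i$ are new. Use variables other than the $x_i$ in the translation, and then replace $P_i(z)$ by $z=x_i$. For the circuits, take the natural order and one gate for each subformula and each assignment of its free variables. ∎

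**Theorem 9.** *For a hereditary class $\mathcal C$ of finite $\Gamma$-structures, the following are equivalent.*

1. *$\mathcal C$ is monadically dependent.*
2. *Every $\mathrm{FO}[\Gamma]$ sentence is equivalent over the ordered members of $\mathcal C$ to an $\mathrm{FO}^{10a}[\Gamma,\preceq]$ sentence.*
3. *The same holds with some fixed $k$ in place of $10a$.*
4. *For some $c$, every $\mathrm{FO}[\Gamma]$ sentence is decided on $\mathcal C$ by constant-depth circuits of size $O(n^c)$.*

*Proof.* Only $4\Rightarrow1$ needs a new argument. Suppose that $\mathcal C$ is not monadically dependent. We use two known results.

- The $\ell$-clique problem on $n$-vertex graphs has no constant-depth circuits of size $O(n^{\ell/4})$ [18].
- Some structure whose finite substructures lie in $\mathcal C$ has a pre-coding configuration defined by an existential formula $\eta$ [6]. This means tuples $\bar d_i$ and elements $c_{ij}$, for $i<j$ in $\mathbb Q$, such that $\eta(\bar d_i,\bar d_j,c_{ij})$ holds, $\eta(\bar d_{i'},\bar d_j,c_{ij})$ fails for $i'<i$, and $\eta(\bar d_i,\bar d_{j'},c_{ij})$ fails for $j'>j$.

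A *grid* consists of a structure whose finite substructures lie in $\mathcal C$, a Boolean combination $\varphi$ of existential formulas with constants, and tuples $\bar g_i,\bar h_j$ and elements $c_{ij}$, for $i,j\in\mathbb Q$. We require that $\varphi(\bar g_i,\bar h_j,c_{kl})$ holds exactly when $(i,j)=(k,l)$.

Grids exist. In the configuration above, use the negative indices as rows and the positive ones as columns, and reindex each kind by $\mathbb Z$. Write $\eta(i,j,z)$ for the instance of $\eta$ at row $i$ and column $j$. By the product Ramsey theorem and compactness, we may assume that $\eta(i,j,c_{kl})$ depends only on how $i$ compares with $k$ and $j$ with $l$. Then
$$\eta(2i,2j,z)\wedge\neg\eta(2i-1,2j,z)\wedge\neg\eta(2i,2j+1,z)$$
holds of $c_{2k,2l}$ exactly when $(i,j)=(k,l)$. Compactness gives a grid.

We next arrange that the tuples of the grid can be recognized, in the manner of the reductions from tuples to elements in [5]. Take a grid with $|\bar g_i|+|\bar h_j|$ minimal. A *mixture* is a pair $(\bar g,\bar h)$ in which each coordinate is copied from the same coordinate of some $\bar g_i$ or $\bar h_j$, with its own index. It *selects* $c_{kl}$ if $\varphi(\bar g,\bar h,c_{kl})$ holds. As before, we may assume that selection depends only on the order type of the row indices together with $k$, and that of the column indices together with $l$.

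Suppose that a mixture selects exactly one $c_{kl}$. By density, $k$ and $l$ are among its indices. If it had a row index other than $k$ or a column index other than $l$, we could turn those coordinates into constants and restrict to small intervals around $k$ and $l$. This would give a smaller grid. Hence the mixture is $(\bar g_k,\bar h_l)$.

Given $n$, form a finite substructure $M_n$ from the following elements:

- the constants of $\varphi$, and the entries of $\bar g_i,\bar h_i$ for $i\in\{1,\dots,n\}$;
- the set $C$ of all $c_{kl}$ with $k,l\in\frac13\mathbb Z\cap[0,n+1]$;
- witnesses for all true instances, on the preceding elements, of the existential formulas that make up $\varphi$.

Then $M_n\in\mathcal C$, and $\varphi$ keeps its truth values on the first two groups. Also $|M_n|=O(n^e)$ for an exponent $e$ depending only on $\varphi$.

Mark $C$, each constant, and the values of each coordinate by monadic predicates. Consider a mixture with indices in $\{1,\dots,n\}$. If it selects some $c_{kl}$ with $k$ or $l$ not among its corresponding indices, then it selects at least two elements of $C$. So the mixtures selecting exactly one element of $C$ are precisely the pairs $(\bar g_i,\bar h_j)$.

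Now mark the elements $c_{ii}$ by $Q$. Given a graph $G$ on $\{1,\dots,n\}$, mark $c_{ij}$ by $P$ when $ij$ is an edge. Consider the sentence asking for marked tuples $\bar x_1,\bar y_1,\dots,\bar x_\ell,\bar y_\ell$ such that each $(\bar x_u,\bar y_v)$ selects exactly one element of $C$, lying in $Q$ if $u=v$ and in $P$ otherwise. It holds exactly when $G$ has an $\ell$-clique. Only $P$ depends on $G$. Item 4 would thus give constant-depth circuits of size $O(n^{ce})$ for $\ell$-clique, for every $\ell$, contradicting [18]. ∎

We now turn to the proof of Theorem 7. Put $p=5a-4$.

**Certificates.** Let $S$ be a finite set and $r\in\mathbb N$. An *$(S,r)$-certificate* for elements $b,b'$ consists of a $p$-tuple $\bar f$, a finite set $T\subseteq\mathrm{cl}(\bar f)$, and a chain $Z^s_0,\dots,Z^s_r$ with witnesses $T$ for each $s\in S$, such that:

1. all the sets $Z_j^s$ are simple over $\mathrm{cl}(\bar f)$;
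2. $b,b'\in Z^s_0$ and $s\notin Z^s_r$, for each $s\in S$;
3. $b$ and $b'$ satisfy the same formulas over $\Gamma$, the predicates $Z^s_j$ and the constants $T$.

The length of $\bar f$ depends on neither $S$ nor $r$.

**Proposition 10.** *Let $S\subseteq\mathbb M$ be finite, let $r\in\mathbb N$, and let $I=(b_i)_{i\in\mathbb Q}$ be a sequence of distinct elements that is fully indiscernible over $S$. Then some pair with the same full type over $S$ as $(b_0,b_1)$ has an $(S,r)$-certificate.*

A *window* is an increasing tuple of $4a-2$ elements of $I$, where increasing refers to the indices. Call a term *invariant* if it takes the same value on all windows. By full indiscernibility, it suffices that it take the same value on two windows, one entirely before the other.

Let $K$ be the set of values of invariant terms. Then $K$ is contained in the closure of every window. Since a window can be chosen beyond any finite part of $I$, the sequence $I$ is fully indiscernible over $S\cup K$. We distinguish two cases.

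**The symmetric case.** Suppose that $I$ is an indiscernible set over $S\cup K$. Choose a sequence $J=(\pi_n)_{n\in\mathbb Q}$ of increasing pairs from $I$, with $\pi_n$ entirely before $\pi_{n'}$ when $n<n'$. It is also an indiscernible set over $S\cup K$. Write $\pi_0=(b,b')$. We use Section 3 with this $J$ and with
$$D=\mathbb M,\qquad P=K,\qquad X=\{b,b'\}.$$

**Lemma 11.** *Every available $|\bar x|$-small relation $\theta(\bar x,\bar y)$ has a base in $K$.*

*Proof.* We begin with an observation.

> $(*)$ For every formula $\eta$ with constants in $K$ and every tuple $\bar t$, one of the two truth values of $\eta(\bar t,\pi_n)$ occurs for at most $|\bar t|$ indices $n$.

Otherwise, choose $|\bar t|+1$ disjoint infinite subsets of $J$, each showing both truth values, and order each like $\mathbb Q$. By (T), each is broken by an entry of $\bar t$. Some entry breaks two of them, contradicting (D).

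Let $\theta_n$ be obtained from $\theta$ by interpreting $X$ as the set of entries of $\pi_n$. Write $\bar t\approx\bar t'$ if the $\theta_n$-links of $\bar t$ and $\bar t'$ agree for all but finitely many $n$. By $(*)$, inequivalent tuples have different links for all but finitely many $n$.

The relation $\approx$ has finitely many classes. Indeed, take $m$ pairwise inequivalent tuples. By (D), some open interval of $J$ is broken by none of their entries. By (T), their links are pairwise different at every index in this interval. The interval has the same type over $K$ as $J$. Saturation therefore gives $m$ tuples with no entry in $\mathrm{Br}$ and with distinct $\theta_0$-links. Lemma 4 bounds $m$.

Let $\bar t_1$ be the lexicographically least tuple. While classes remain, let $\bar t_{h+1}$ be the least tuple inequivalent to $\bar t_1,\dots,\bar t_h$. We show by induction that these least tuples exist and have their entries in $K$. This is clear for $\bar t_1$.

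Suppose it holds up to $h$, and let $l\le h$. As $|\bar y|\le a-1$, observation $(*)$ shows that $\bar t\approx\bar t_l$ holds exactly when the links agree at a majority of any given $2a-1$ indices. This is a simple condition on $\bar t$, with constants from $K$ and from the window formed by those $2a-1$ pairs. By (C), $\bar t_{h+1}$ exists, and its entries are given by the same terms on every such window. These terms are invariant.

Let $T$ be the resulting set of representatives. No element of $K$ breaks $J$, so the links of members of $T$ consist of tuples from $\mathrm{Br}$. If $\bar t$ has no entry in $\mathrm{Br}$, then by (T) its link agrees with that of its representative at every index, including $0$. So every exceptional tuple has an entry in $\mathrm{Br}$, and $T$ is a base. ∎

Both $b$ and $b'$ break $J$, so we can apply Lemma 6 to $E=X$. We obtain a chain of length $r$ with $b,b'$ in its core and witnesses in $K$. Its sets lie in $\mathrm{Br}$, and hence avoid $S$. Use this chain for every $s\in S$.

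For $\bar f$ take a window containing $b$ and $b'$, padded to length $p\ge4a-2$. The sets of the chain are defined from $X$ and constants in $K$. Exchanging $b$ and $b'$ preserves $X$ and all types over $K$, which gives condition 3. Proposition 10 follows in this case.

**The ordered case.** Suppose now that $I$ is not an indiscernible set over $S\cup K$. Then some formula detects the order of the indices. We first reduce this formula to an atom.

A *ladder* for a constant-free formula $\varphi$ is a sequence $(\bar c_i,\bar v_i)_{i\in\mathbb Q}$, fully indiscernible over a finite set $B\supseteq S$, with the three properties below. Here $c_i^l$ is the $l$-th entry of $\bar c_i$, and $\bar c_i^{<l}$ is the tuple of the earlier entries.

- **(L1)** $(c_0^1,c_1^1)$ has the same full type over $S$ as $(b_0,b_1)$.
- **(L2)** For each $l>1$ there is a formula $\chi_l$ with constants in $B$ such that $\chi_l(c_i^l,\bar c_i^{<l})$ holds for all $i$, but $\chi_l(c_i^l,\bar c_h^{<l})\wedge\chi_l(c_h^l,\bar c_i^{<l})$ fails for $i\ne h$.
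- **(L3)** $\varphi(\bar c_i,\bar v_j)$ has one truth value for $i<j$ and the other for $i>j$.

**Lemma 12.** *Some atomic formula has a ladder.*

*Proof.* Adjacent transpositions generate all permutations. So some formula with constants in $S\cup K$ changes its truth value when two adjacent entries of an increasing tuple from $I$ are exchanged. Let $\bar d$ list its constants and its other arguments. On a suitable open interval of indices, $\bar c_i=(b_i)$ and $\bar v_i=(b_i,\bar d)$ form a ladder.

Take a shortest $\varphi$ that has a ladder, written using only Boolean connectives and $\exists$. It is not a Boolean combination of shorter formulas, since one of them would satisfy (L3). Suppose that $\varphi=\exists z\,\varphi'(\bar x,z,\bar y)$. Assume that it holds for $i<j$; the other case is the mirror image. Choose $u$ with $\varphi'(\bar c_0,u,\bar v_1)$.

*Case 1: $\varphi'(\bar c_i,u,\bar v_1)$ holds for infinitely many $i<0$.* It fails for all $i>1$. Fix $n$ and $j\in\{1,\dots,n\}$. By indiscernibility of $(\bar c_i)$, there is a tuple $\bar w_j$ such that $\varphi'(\bar c_i,\bar w_j)$ holds for the integers $1\le i<j$ and fails for the integers $j<i\le n$. Extraction from the sequences $(\bar c_i,\bar w_i)$ gives a ladder for $\varphi'$.

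*Case 2: it holds for only finitely many $i<0$.* By (T), $u$ breaks the part of the ladder with indices below $1/2$. By (D), it does not break the part above $1/2$. Using (T) again, $\varphi'(\bar c_0,u,\bar v_j)$ holds for all $j>1/2$.

Fix $n$ and $i\in\{1,\dots,n\}$. Map $\{1,\dots,n+1\}$ increasingly into $\mathbb Q$ as follows. Send $i$ to $0$, the smaller indices to negative indices outside the finite set above, and the larger indices into $(1/2,1]$, with $n+1\mapsto1$. Indiscernibility then gives an element $u_i$ such that, for integer indices,
$$\varphi'(\bar c_i,u_i,\bar v_j)\quad(i<j\le n+1),\qquad\neg\varphi'(\bar c_h,u_i,\bar v_{n+1})\quad(1\le h<i).$$
For $j<i$ the formula $\varphi'(\bar c_i,u_i,\bar v_j)$ fails, because $\varphi(\bar c_i,\bar v_j)$ does. Append $u_i$ to $\bar c_i$, and add $\bar v_{n+1}$ to the parameters. The formula $\varphi'(\bar x,z,\bar v_{n+1})$ gives (L2) for the new entry. Extraction again gives a ladder for $\varphi'$.

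Both cases contradict minimality, so $\varphi$ is atomic. ∎

Fix a ladder for an atom $\alpha$. Discard the entries of $\bar v_i$ that $\alpha$ does not use, and let $\bar u_i$ be the subtuple of $\bar c_i$ that it uses. Both are nonempty by (L3), so $|\bar v_i|\le a-1$. Let $d_l$ be the depth of $\chi_l$, and put
$$r_l=a2^{d_l},\qquad L=\sum_l r_l,\qquad R=4r+2L .$$

For $j<j'$, let $E_{jj'}$ be the set of tuples $\bar u$ on which $\alpha(\bar u,\bar v_j)$ and $\alpha(\bar u,\bar v_{j'})$ differ. It contains $\bar u_i$ whenever $j<i<j'$.

We use Section 3 with
$$J=(\bar v_j)_{j<5/2},\qquad D=P=\mathrm{cl}(\bar v_1,\bar v_2,\bar v_3,\bar v_4),\qquad X=\emptyset .$$
By (T), $E_{12}$ is $1$-small. Lemmas 5 and 6 give a chain $Z_0,\dots,Z_R$, simple over $D$ and with witnesses in $D$, whose core meets every tuple of $E_{12}$. Moreover $Z_R\cap D\subseteq\mathrm{Br}$.

Every tuple of $E_{34}$ has an entry outside $Z_R$. Otherwise (C) would give a tuple of $E_{34}$ inside $Z_R\cap D$. All its entries would break $J$, and by (T) one of them would also break $(\bar v_j)_{j>5/2}$. This contradicts (D).

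The *level* of an element is the least $j$ such that it lies in $Z_j$, or $R+1$ if there is none. Let $i$ range over one of the open intervals $(1,2)$, $(2,3)$, $(3,4)$. By full indiscernibility, the level of each $c_i^l$ is constant there.

We claim that on each of these intervals, the levels of the entries of $\bar c_i$ differ by at most $L$. Let $m$ be the largest level in $\bar c_i^{<l}$, and suppose that $c_i^l$ has level greater than $m+r_l$. Apply Lemma 3 to the formulas $\chi_l(c_i^l,\bar x)$ and the chain $Z_m,\dots,Z_{m+r_l}$. The constant $c_i^l$ disappears, so these formulas define only finitely many relations on $Z_m$. Two indices give the same relation, which contradicts (L2). The same argument, applied to the formulas $\chi_l(z,\bar c_i^{<l})$, shows that $c_i^l$ lies at most $r_l$ levels below the lowest entry of $\bar c_i^{<l}$. Summing over $l$ proves the claim.

Let $\lambda_1,\lambda_2,\lambda_3$ be the levels of $c_i^1$ on the three intervals. For $i\in(1,2)$ some entry of $\bar u_i$ has level $0$, and for $i\in(3,4)$ some entry has level $R+1$. Therefore $\lambda_1\le L$ and $\lambda_3\ge R+1-L$, so $\lambda_3-\lambda_1>4r$.

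Apply the terms and formulas defining the chain to $\bar v_2,\dots,\bar v_5$ in place of $\bar v_1,\dots,\bar v_4$. By full indiscernibility over $S$, this gives a second chain, and each $s\in S$ has the same level in both. In contrast, the two levels of $c_i^1$ are
$$(\lambda_2,\lambda_1)\ \text{ for } i\in(2,3),\qquad(\lambda_3,\lambda_2)\ \text{ for } i\in(3,4).$$
On one of these intervals they differ by more than $2r$. Choose $i<i'$ there, and put $b=c_i^1$ and $b'=c_{i'}^1$.

For each $s\in S$, the levels of $s$ and $b$ differ by more than $r$ in one of the two chains. A segment of that chain, or of its reversal, has length $r$, contains $b,b'$ in its core, and avoids $s$.

Let $\bar f$ list $\bar v_1,\dots,\bar v_5$, padded to length $p\ge5(a-1)$. All the sets are simple over $\mathrm{cl}(\bar f)$, and the witnesses can be taken there. Since $b$ and $b'$ have the same full type over $\bar f$, condition 3 holds. Together with (L1), this completes the proof of Proposition 10. ∎

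**Translation from $\mathrm{FO}[\Gamma]$ to $\mathrm{FO}^{10a}[\Gamma,\preceq]$.** Certificates now let us reuse variables at every quantifier.

*Proof of Theorem 7.* Equivalence is understood over the ordered members of $\mathcal C$. Call a constant-free $\mathrm{FO}[\Gamma,\preceq]$ formula *narrow* if its width is at most $2p+3=10a-5$. Let $\bar e$ be a tuple of $p+1$ variables. A *narrow constant* is a function of $\bar e$ whose graph is defined by a narrow formula $\delta(z,\bar e)$.

We record two closure properties.

- A simple formula with narrow constants is equivalent to a narrow formula. To see this, quantify the values of the constants immediately in front of each atom. Outside the formulas $\delta$, the width is at most $a+p+1$.
- The least solution of a narrow formula $\varphi(z,\bar e)$, taken to be the least element of the domain if there is no solution, is a narrow constant.

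It follows that all terms in $\bar e$ are narrow constants. We prove the following statements by induction on $q$.

- $(A_q)$ Every sentence of rank at most $q$ with narrow constants is equivalent to a narrow formula in $\bar e$.
- $(B_q)$ Every formula $\psi(y)$ of rank at most $q$ with narrow constants is equivalent to a narrow formula in $y,\bar e$.

The first closure property gives $(A_0)$. Clearly $(A_q)$ and $(B_q)$ imply $(A_{q+1})$. It remains to derive $(B_q)$ from $(A_q)$. Let $\psi(y)$ have depth $d$ and constants $\bar s=(s_1,\dots,s_m)$, and put $r=a2^d$.

*Formulas for certificates.* A *format* specifies terms in a $p$-tuple of variables $\bar f$ for a finite set $T$. It also specifies simple formulas, with terms in $\bar f$ as constants, for sets $Z_j^h$ with $1\le h\le m$ and $0\le j\le r$. With each format we associate a formula $\gamma(y,y',\bar s)$. It says that for some $\bar f$:

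1. each $Z^h_0,\dots,Z^h_r$ is a chain with witnesses $T$;
2. $y,y'\in Z_0^h$ and $s_h\notin Z_r^h$, for each $h$;
3. $y$ and $y'$ agree on all formulas $\xi$ of rank at most $q$ and depth at most $d$, over $\Gamma$, the predicates $Z^h_j$ and the constants $T$.

There are finitely many such $\xi$ up to logical equivalence, so $\gamma$ is first-order.

*Soundness.* Suppose that $\gamma(y,y',\bar s)$ holds. Apply Lemma 3 to $\psi$ with each of the $m$ chains in turn, treating the sets of earlier chains as monadic predicates. Neither depth nor rank increases, and the $h$-th step removes $s_h$ unless it belongs to $T$. We obtain one of the formulas $\xi$, and it agrees with $\psi$ on the intersection of the cores. Hence $\psi(y)\leftrightarrow\psi(y')$.

*Width.* When $\bar s$ is given by narrow constants, $\gamma$ is equivalent to a narrow formula. Item 1 is a simple sentence whose constants are terms in $\bar f$. Each set $Z^h_j$ is defined by a narrow formula in $z,\bar f$, and $s_h\notin Z^h_r$ is expressed by
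$$\exists z\,\big(\delta_h(z,\bar e)\wedge\neg Z^h_r(z,\bar f)\big).$$

In item 3, substitute the simple definitions of the predicates $Z^h_j$ into $\xi$. This does not increase the rank. Now regard $y$ as a constant. Then $\xi(y)$ is a sentence of rank at most $q$ whose constants are terms in the $p+1$ variables $\bar f,y$. By $(A_q)$, it is equivalent to a narrow formula in $\bar f,y$, in which $\bar e$ is not free. The same applies to $\xi(y')$. The conjunction of all these formulas has free variables among $\bar e,\bar f,y,y'$, which are $2p+3$ in number.

*Finitely many formats suffice.* We claim that there are a number $N$ and a finite disjunction $\gamma^*$ of formulas $\gamma$ with the following property. In every ordered member of $\mathcal C$, and for every value of $\bar s$, any $N$ distinct elements include two related by $\gamma^*$.

Otherwise, compactness and extraction give a model $\mathbb M$, a tuple $\bar s$, and a sequence of distinct elements, fully indiscernible over $\bar s$, in which no two elements satisfy any $\gamma$. By Proposition 10, some pair with the same full type over $\bar s$ as two of these elements has a certificate. That pair satisfies the formula $\gamma$ of the corresponding format, a contradiction.

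*Representatives.* The relation $\gamma^*$ is symmetric. Write $y\sim y'$ for $y=y'\vee\gamma^*(y,y',\bar s)$. Let $c_1$ be the least element. Let $c_{j+1}$ be the least element that is $\sim$-related to none of $c_1,\dots,c_j$, or $c_1$ if there is no such element. These are narrow constants. By the choice of $N$, every element is $\sim$-related to one of $c_1,\dots,c_N$. Soundness gives
$$\psi(y)\ \equiv\ \bigvee_{j\le N}\big(y\sim c_j\wedge\psi(c_j)\big).$$
Each $\psi(c_j)$ is a sentence of rank at most $q$ with narrow constants, so $(A_q)$ applies to it. This proves $(B_q)$.

Finally, apply $(A_q)$ to the given sentence, with $q$ its rank, and quantify $\bar e$ existentially. The result has width at most $10a-5$, so it can be written with at most $10a$ variables. ∎

**Remark 13.** On infinite structures, a dense order cannot replace the well-order. For each $k$, take two non-isomorphic finite graphs of maximum degree three that $k$ variables do not distinguish [7]. Replace each vertex by a countably infinite class of twins, and record these classes by an equivalence relation. The resulting structures form a monadically dependent class, and the two structures of each pair are distinguished by an FO sentence. Order each like $\mathbb Q$, with every twin class dense. Duplicator's strategy in the $k$-pebble game lifts, because every open interval meets every class.

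## 5 Conclusion

Among hereditary classes of finite relational structures, monadic dependence is exactly the condition under which an order reduces monadic first-order logic to a fixed number of variables. It is also exactly the condition under which first-order properties have constant-depth circuits of a fixed polynomial size. No compatibility between the relations and the order is needed.

Our translation uses compactness, so it gives no bound on the size of the resulting sentence. We have not tried to optimize the constant $10a$, and we do not know the least number of variables that works for graphs. For interval-preserving relations, the result of [12] remains sharper: it is effective, uses three variables and covers dense orders. Remark 13 suggests that a general theorem for dense orders needs a further hypothesis excluding such symmetries.
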